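# Why decrease-key can be as cheap as sorting in external memory, and extract-min cannot

Claude

*Autonomous unpublished manuscript*

**Abstract.** A deterministic comparison-based priority queue is described for the external memory model. Its Insert and Decrease-Key operations take $O(\frac1B\log_{M/B}\frac NB)$ amortized I/Os, the cost per item of sorting, while Extract-Min and Delete take $O(\frac1B\log\frac NM)$. The previous structure with this Decrease-Key bound [Iacono, Jacob and Tsakalidis, ESA 2019] spends at least $M^\varepsilon/B$ on Extract-Min. As a consequence, single-source shortest paths in an undirected graph with arbitrary positive weights can be found in $O(V+\mathrm{sort}(E))$ I/Os whenever $B\ge\log V$. Two lower bounds explain the asymmetry. The Decrease-Key bound is optimal for comparison-based structures. In the cell-probe model, some operation must cost $\Omega(\frac1B\frac{\log N}{\log\log N})$ whenever $B\ge\log^3N$ and $M\le N^{1/4}$. This replaces $\log B$ by $\log N$ in the bound of Eenberg, Larsen and Yu [STOC 2017], and matches the upper bound of Jiang and Larsen [SODA 2019].

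| | Insert, Decrease-Key | Extract-Min, Delete |
|---|---|---|
| Tournament tree [KS96] | $\log\frac NB$ | $\log\frac NB$ |
| Jiang and Larsen [JL19], randomized | $\log\frac NB/\log\log N$ | $\log\frac NB/\log\log N$ |
| Iacono, Jacob and Tsakalidis [IJT19] | $\log_{M/B}\frac NB$ | at least $M^\varepsilon$ |
| **Ledger heap (Theorem 6)** | $\log_{M/B}\frac NB$ | $\log\frac NM$ |
| Lower bound of [ELY17] | | $\log B/\log\log N$ |
| **Our lower bounds (Theorems 1, 2)** | $\log_{M/B}\frac NM$ | $\log N/\log\log N$ |

*Table 1: Amortized costs, in units of $1/B$ I/Os and up to constant factors. The lower bounds in the last column are on the most expensive operation. They apply to that column once the first column is smaller.*

## 1 Introduction

Dijkstra's algorithm performs one Extract-Min per vertex and up to one Decrease-Key per edge. Fibonacci heaps [FT87] matter because they make the frequent operation cheap and leave the logarithmic cost on the rare one. Not every kind of heap can do this. Fredman [Fre99] showed that heaps resembling pairing heaps need balance information for it. Iacono [Iac13], and then Iacono and Özkan [IÖ14], showed that it is impossible in the pure heap model however much information is stored. Iacono traced the difference to one ability: distributing items among $O(\log n)$ buckets at constant cost each.

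In external memory, no counterpart of the Fibonacci heap has been known. Following a pointer to an item costs a whole I/O, while an operation should cost only about $1/B$. A Decrease-Key must therefore be buffered without finding the item it refers to.

Without Decrease-Key, every operation can be done at the cost per item of sorting [Arg03, FJKT99]. With it, the tournament tree of Kumar and Schwabe [KS96] and its cache-oblivious successors [BFMZ04, CR04] pay $O(\frac1B\log\frac NB)$ for every operation. Eenberg, Larsen and Yu [ELY17] proved that some loss is unavoidable, with a lower bound of $\Omega(\frac1B\frac{\log B}{\log\log N})$. Jiang and Larsen [JL19] removed a $\log\log N$ factor from the upper bound by hashing. These two bounds meet only when $B=N^{\Omega(1)}$.

That lower bound does not say *which* operation is expensive. Iacono, Jacob and Tsakalidis [IJT19] brought Decrease-Key down to the sorting bound, but raised the cost of Extract-Min to $O(\lceil\frac{M^\varepsilon}B\log_{M/B}\frac NB\rceil\log_{M/B}\frac NB)$.

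We show that this trade-off is unnecessary. Our *ledger heap* performs Decrease-Key at the sorting bound, with an Extract-Min as fast as that of the tournament tree. It uses the ability singled out in [Iac13], which external memory does provide. Each new key goes directly into one of $O(\log N)$ buckets, and the item's old key is left where it is. The main difficulty is that the buckets fill with obsolete keys, so their sizes do not reveal how many items they hold. We give a rule for merging buckets that uses only these misleading sizes, and a potential function under which an obsolete key costs only a constant.

For undirected shortest paths, Kumar and Schwabe obtained $O(V+\frac EB\log\frac EB)$ I/Os. This was improved by a $\log\log$ factor in [JL19], to $\mathrm{sort}(E)$ for graphs with $E\ge V^{1+\varepsilon}$ in [IJT19], and for sparse graphs by Meyer and Zeh [MZ06]. For $B\ge\log V$ we obtain $O(V+\mathrm{sort}(E))$ at every density. This is the bound of Munagala and Ranade [MR99] for unweighted breadth-first search.

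We also close the gap between [ELY17] and [JL19] for all $B\ge\log^3N$. It follows that, when Decrease-Key is cheap, our Extract-Min is within an $O(\log\log N)$ factor of optimal.

The operations are defined in §2 and the model in §3. The lower bounds are in §4, the ledger heap in §5, and shortest paths in §6. These three sections can be read independently. We close with comments in §7.

## 2 The priority queue abstract data type

Each item has a distinct *name* and a *key*. Items are ordered by the pair (key, name). The operations are as follows.

- **Update**$(x,\kappa)$: If $x$ is absent, insert it with key $\kappa$. Otherwise, replace its key by $\kappa$ if $\kappa$ is smaller. This covers both Insert and Decrease-Key.
- **Extract-Min**$()$: Remove and return the first item, or report that the queue is empty.
- **Delete**$(x)$: Remove $x$ if it is present.

The last two are called *removals*.

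## 3 The external memory model

The machine [AV88] has a memory of $M$ words and a disk divided into blocks of $B$ words. Only block transfers, or I/Os, are charged. Arguments arrive in memory and results are returned there. We assume that $M/B$ is at least a sufficiently large constant, and that $N\ge M$ bounds the number of items in the queue. Logarithms are base two unless marked, and in upper bounds they are taken to be at least 1. We write $\mathrm{sort}(n)=\frac nB\log_{M/B}\frac nB$.

In a *comparison-based* structure, each name or key occupies a word. It can be copied, and compared with others while in memory, but nothing else can be done with it.

In the *cell-probe* model, words have $w=\Theta(\log N)$ bits, with $w\ge\log N$. Names come from $\{1,\dots,N\}$ and a block address fits in a word. Any encoding and any computation are allowed, and a single I/O may both read and overwrite a block.

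## 4 Lower bounds

### 4.1 Statement of results

**Theorem 1.** *Let $N\ge8M$. In any deterministic comparison-based priority queue, whatever the amortized cost of removals, Update has amortized cost $\Omega\big(\frac1B\frac{\log(N/M)}{\log(M/B)}\big)$.*

For $N\ge M^2/B$ this is $\Omega(\frac1B\log_{M/B}\frac NB)$.

**Theorem 2.** *Let $B\ge\log^3N$ and $M\le N^{1/4}$. In the cell-probe model, any priority queue that never errs, even a randomized one, has expected amortized cost $\Omega\big(\frac1B\frac{\log N}{\log\log N}\big)$ for some operation.*

### 4.2 Proof of Theorem 1

This is a counting argument in the style of [AV88, AKL93]. Give all items the same key. Perform Updates on $N$ fixed distinct real names, then $X$ more Updates on names chosen among these, and then $N+1$ Extract-Mins. Let $T$ be the largest number of I/Os used on any of these $N^X$ inputs.

Tell the structure, at all times, the order of the names in its memory, including ties. An arriving name has at most $2M+1$ possible positions in this order. The names in a block were in memory together when it was written, so their order is already known. Reading a block therefore has at most $\binom{2M+B}{B}\le(3eM/B)^B$ outcomes.

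The sequence of outcomes determines the input. To see this, suppose that one of the last $X$ Updates is not connected, by a chain of observed ties, to one of the first $N$. Slightly increase its name, together with all names so connected to it. No outcome changes, but there are now $N+1$ items, and the last Extract-Min wrongly reports an empty queue. Hence
$$N^X\le(2M+1)^{N+X}(3eM/B)^{BT}.$$
As $X\to\infty$, the cost of the removals becomes negligible and the theorem follows. ∎

### 4.3 Overview of the proof of Theorem 2

The hard sequence consists of nested stretches. A stretch begins by inserting a set of names, contains many Deletes, and ends by extracting what remains of the set. A small share of its Deletes hit the set, and half of them hit nothing.

To omit a name at the end, the structure must be certain that it was deleted. While a sub-stretch is running, however, the structure cannot afford to find out which of its Deletes are the hits. It must therefore read a constant fraction of *all* of them again later. This happens at each of $\Theta(\log N/\log\log N)$ levels.

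The nested stretches, and the distinction between reads during and after a sub-stretch, follow [ELY17]. Charging each I/O to one node of the hierarchy is the information transfer method [PD06]. Our sequence aims an equal share of the Deletes at each level, and we analyze it by direct counting. Throughout, $N$ is sufficiently large.

### 4.4 The sequence

Let $\beta$ and $k_0$ be the least powers of two with $\beta\ge w^4$ and $k_0\ge Mw$. Let $h$ be the largest power of two such that $n=k_0\beta^h\le N^{1/3}$. Then $h=\Theta(\log N/\log\log N)$. Fix a set $\mathcal U$ of names whose size is a power of two in $(N/4,N/2]$, and $h$ further names called *sentinels*.

Take a complete $\beta$-ary tree of height $h$, with the leaves at level 0. A node at level $i$ stands for a stretch of operations containing $k_i=k_0\beta^i$ Deletes. For each $i\ge1$, partition $\mathcal U$ into $\ell_i=16k_i/h$ *slots* of equal size. Each node $v$ at level $i$ independently draws a set $X_v$ with one uniformly random name from every slot. Its stretch is:

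1. Update$(x,2i)$ for each $x\in X_v$, and an Update of the $i$th sentinel with key $2i+1$.
2. The stretches of its children, in order.
3. Extract-Min, repeated until the $i$th sentinel is returned.

The stretch of a leaf consists of $k_0$ independent Deletes. With probability $1/2$, a Delete is a *miss*: its name is uniform in $\mathcal U$. Otherwise it *aims* at a uniformly random level $i$ and a uniformly random slot of that level. Its name is then the member of $X_v$ in that slot, where $v$ is the leaf's ancestor at level $i$.

The sets have total size $16n$, so there are $O(n)$ operations. An *accident* is an equality between two independently drawn names, that is, members of different sets or misses. The probability of any accident is at most $(17n)^2/|\mathcal U|=o(1)$.

Set $\delta=\log N/(400w)$, which is bounded below by a positive constant. Assume for contradiction that the expected number of I/Os is at most $\delta hn/B$. Fix the structure's random bits so that this remains true.

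### 4.5 Choosing a stretch

Consider a node $v$ and a child $c$ whose stretch has $k$ Deletes. Let $p$ be the number of I/Os during $c$. Let $Q$ be the set of blocks that are accessed during $c$ and accessed again after $c$ but during $v$.

Charge each block of $Q$ to its first access after $c$. That access and the preceding access to the same block determine $v$ and $c$. So the sum of $|Q|$ over all pairs $(v,c)$ is at most the total number of I/Os.

Choose the level $i$ of $v$ uniformly, and then $c$ uniformly at level $i-1$. Then $\mathbb E[p/k]\le\delta h/B$ and $\mathbb E[|Q|/k]\le\delta/B$. By Markov's inequality, there is a fixed pair $(v,c)$ for which
$$p\le hk/B\qquad\text{and}\qquad|Q|\le10\delta k/B\tag{1}$$
with probability at least $0.8$.

A Delete in $c$ is *free* if it is a miss or aims at level $i$. Let $k'$ be the number of free Deletes. A slot of level $i$ is *spoiled* if a Delete in $v$ but outside $c$ aims at it. Write $\ell=\ell_i=16\beta k/h$. The expected number of spoiled slots is at most $\ell/32$. By Chernoff bounds, with probability $1-o(1)$ we have $k'\ge k/4$ and at most $\ell/16$ spoiled slots.

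Now fix which Deletes are free, and all random choices other than $X=X_v$ and the outcomes of the free Deletes. We can do this so that the two bounds just stated hold, and so that with conditional probability at least $1/2$, (1) holds and there is no accident.

Let $Y=(y_1,\dots,y_{k'})$ be the names of the free Deletes. Given $X$, they are independent. Each is a *hit*, uniform in $X$, with probability $1/(h+1)$, and a miss otherwise. The state at the start of $c$ depends only on $X$.

### 4.6 Summaries

The *summary* of a run is $\sigma=(A,Q,\mu,D,\mu',D')$, where:

- $A$ is the list of addresses accessed during $c$;
- $\mu$ is the memory, and $D$ the contents of the blocks in $A$, at the start of $c$;
- $\mu'$ is the memory, and $D'$ the contents of the blocks in $Q$, at the end of $c$.

Under (1), the pair $(A,Q)$ has at most $2^\gamma$ values, where
$$\gamma=O(hkw/B)=o(k/h).\tag{2}$$
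The last equality uses $B\ge\log^3N$ and $h=o(\log N)$.

A vector $Y'\in\mathcal U^{k'}$ *fits* $\sigma$ if running $c$ on $Y'$, starting from $\mu$ and $D$, accesses exactly the list $A$ and ends with $\mu'$ and $D'$. Let $K(\sigma)$ be the set of names that occur in every fitting vector. Since $Y$ fits its own summary, $|K(\sigma)|\le k$.

**Lemma 3.** *If there is no accident, every hit in an unspoiled slot belongs to $K(\sigma)$.*

*Proof.* Suppose that such a hit $x$ is missing from a fitting vector $Y'$. Run the sequence with $Y'$ in place of $Y$. At the end of $c$, the two runs have the same memory, and their disks differ only in blocks of $A$ outside $Q$. The original run does not access those blocks during the rest of $v$. So the two runs proceed identically, and both return the $i$th sentinel without returning $x$.

In the second run, however, $x$ is inserted with key $2i$ and is named by no other operation of $v$. The extractions at the descendants of $v$ stop at sentinels with smaller keys. Thus $x$ is still present when the $i$th sentinel is returned, which is an error. ∎

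**Lemma 4.** *The probability that (1) holds and at least $k'/4$ of the $y_t$ are misses lying in $K(\sigma)$ is $o(1)$.*

*Proof.* Fix $X$. Then $\mu$ is fixed and $A$ determines $D$. So the number of summaries satisfying (1) is at most $2^{\gamma+Mw+10\delta kw}\le2^{2k}N^{k/40}$. For each of them, a given $y_t$ is a miss lying in $K(\sigma)$ with probability at most $k/|\mathcal U|\le N^{-1/2}$. The probability that this happens for at least $k'/4\ge k/16$ positions is at most $2^kN^{-k/32}$. A union bound completes the proof. ∎

### 4.7 The hits cannot be singled out

Write $\varphi=(A,Q,\mu,D)$. Given $\varphi$ and $Y$, simulating $c$ yields the rest of the summary, and hence a set $K(\varphi,Y)$. A *sample* is a vector $Y$ together with the information of which positions are hits. Call it *$\varphi$-good* if the simulation accesses exactly $A$, at most $k'/2$ positions have names in $K(\varphi,Y)$, and these positions include every hit in an unspoiled slot.

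**Lemma 5.** *The probability that (1) holds and the sample is good for the $\varphi$ of its own run is less than $1/3$.*

*Proof.* Suppose not. Then for at least a $1/6$ fraction of the sets $X$, the conditional probability is at least $1/6$. For fixed $X$, at most $2^\gamma$ values of $\varphi$ occur. So for each of these sets $X$, there is a single $\varphi$ for which a sample is good with probability at least $2^{-\gamma}/6$.

Draw $X$, and then draw $s=w^3$ samples independently given $X$. The probability that some $\varphi$ satisfying (1) makes all of them good is at least
$$6^{-(s+1)}2^{-\gamma s}.\tag{3}$$

To bound the same probability from above, fix $\varphi$ and reveal the samples one at a time. A slot is *old* if it is spoiled or contains a name from an earlier sample. Condition on the earlier samples and on $X$ in the old slots. The remaining members of $X$ are still independent and uniform in their slots.

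In the next sample, the slots of the positions are uniform and independent, both of each other and of which positions are hits. A position is *late* if its slot is old or is the slot of an earlier position of this sample. Whatever the earlier positions are, this has probability at most $1/16+sk/\ell=1/16+o(1)$. So there are at most $k'/8$ late positions, except with probability $e^{-\Omega(k)}$.

A position is *fresh* if its slot is not old and is used by no other position. The number of positions that are not fresh is at most twice the number of late ones, hence at most $k'/4$.

Condition on all the slots, and on everything about the positions that are not fresh. The name at a fresh position is uniform in its slot, whether it is a hit or a miss. Therefore, even given all the names, the fresh positions are hits independently with probability $1/(h+1)$.

The names determine $K(\varphi,Y)$. If the sample is good, at least $k'/4$ fresh positions lie outside this set, and all of them are misses. So the conditional probability that the sample is good is at most
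$$e^{-\Omega(k)}+\Big(1-\frac1{h+1}\Big)^{k/16}\le2^{-ak/h}$$
for a constant $a>0$.

There are at most $2^{\gamma+Mw+hkw}\le2^{3hkw}$ values of $\varphi$. Hence the probability in question is at most $2^{3hkw-sak/h}$. By (2), and because $3hkw/s=o(k/h)$, this is smaller than (3). ∎

### 4.8 Putting it together

With probability at least $1/2$, (1) holds and there is no accident. By Markov's inequality, there are at most $k'/4$ hits with probability $1-o(1)$. Lemmas 3 and 4 then show that, with probability at least $1/2-o(1)$, (1) holds and the sample is good for its own $\varphi$. This contradicts Lemma 5. So the $O(n)$ operations require $\Omega(hn/B)$ I/Os in expectation, which proves Theorem 2. ∎

## 5 The ledger heap

### 5.1 Purpose

**Theorem 6.** *There is a deterministic comparison-based priority queue, using $O(N/B)$ blocks, in which Update takes $O(\frac1B\log_{M/B}\frac NB)$ amortized I/Os, and Extract-Min and Delete take $O(\frac1B\log\frac NM)$. The first item can be inspected at no cost.*

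### 5.2 Implementation of operations

Fix $m=\Theta(M)$, with $m\ge B$, small enough that the $O(m)$ words needed below fit in memory.

**Records and sets.** Every Update creates a *record* (name, key, time). A record is *live* if its name has not been removed since its creation, and *dead* otherwise. The key of an item is the smallest key among its live records.

Pivots divide the ordered pairs (key, name) into $r$ intervals. The set $S_j$ consists of the stored records in the $j$th interval. Its size $s_j$ counts all of them, including dead records and records that share a name. Each set is a linked list of *runs*, and each run is sorted by name.

A directory on disk holds the pivot, size and list of every set. It also holds a *stamp* for the set: a time such that every dead record in the set died after that time. To *join* two adjacent sets, discard the pivot between them, concatenate their lists and keep the earlier stamp. This takes $O(1)$ I/Os.

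**The ledger.** Each removal is entered in a *ledger* as a pair (name, time). The newest entries, fewer than $m$ of them, form one list. The others are grouped chronologically into lists of lengths $m2^i$, with longer lists being older, and with one or two lists of each length up to the largest. When a third list of some length appears, the two oldest of that length are merged. This is the layout of an exponential histogram [DGIM02]. Every list is sorted by name.

**Cleaning.** To *clean* a set, merge its runs into one. Merge the ledger lists containing the removals since its stamp, and scan the two results together. Discard the dead records, and among live records with the same name keep only one with the smallest key. Finally, set the stamp to the current time. Live records with the same name will all die at the same moment, so cleaning loses nothing.

**Rounds.** Operations are served in *rounds* of $m$. At the start of a round, $S_1$ has just been cleaned, and either $s_1=m$, or $r=1$ and $s_1\le m$. A copy of $S_1$ is loaded into memory. The operations of the round are performed on this copy as if it were the whole queue, and the new records and ledger entries are collected in memory.

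This gives correct answers. By induction, the copy and the true queue agree on the items that lie in the first interval. If $r=1$, that is all of them. Otherwise the interval begins with $m$ items and each operation removes at most one, so it contains the minimum whenever that is requested.

Three steps follow each round.

1. **Flush.** Distribute the new records among the sets, adding at most one run to each. Add the removals to the ledger.
2. **Refill.** Clean $S_1$. While $s_1<m$ and $r>1$, join $S_1$ with $S_2$ and clean the result. Then *split* $S_1$, in (key, name) order, into sets of sizes $m,m,2m,4m,\dots$, of which the last may be incomplete. Each is a single run stamped with the current time.
3. **Consolidate.** For $j=2,3,\dots$ in turn, join $S_j$ with $S_{j+1}$ as long as $S_{j+1}$ exists and
$$s_j+s_{j+1}\le4s_{j-1}.$$

Splitting $x$ records takes $O(1+x/B)$ I/Os. Remove the last piece, and then repeatedly halve what remains. Each step is a linear-time selection [BFPRT73], which uses only scans, followed by a scan that preserves the order by name.

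**Phases.** A *phase* starts with one clean set of $N_0$ records and an empty ledger, and begins with a Refill and a Consolidate. It lasts $\max(1,\lceil N_0/m\rceil)$ rounds. Then all the sets are joined and cleaned by sorting, and the next phase begins. Thus a phase involves at most $\bar n=3\max(N_0,m)=O(N)$ records and ledger entries.

**Comparison to partition-based heaps.** Keeping $O(\log n)$ sets between pivots, splitting at the front and forgetting pivots farther back, comes from lazy search trees [SW20] and partition-based heaps [BIRW26]. There, Decrease-Key follows a pointer and takes the item out of its old set, so the sizes are exact. Here the old record stays, and a set can shrink arbitrarily when it is cleaned.

**Comparison to the tournament tree.** In [KS96], every operation sends a signal through as many as $\Theta(\log N)$ levels. Here an Update goes directly to its set. Only removals are brought to the attention of all the sets.

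### 5.3 Potential

Consider one phase. Let $u$ be the number of its Updates and $d$ the number of its removals. It has $R\le1+(u+d)/m$ Refills. Let $J$ be the number of joins made during these Refills.

**Lemma 7.** *There are always at most $L$ sets, for some $L=O(\log\frac NM)$.*

*Proof.* After Consolidate, $s_{j+1}+s_{j+2}>4s_j$ whenever $j+2\le r$, because later joins in the pass only enlarge the left side. So one of the two sets after $S_j$ is more than twice as large as $S_j$. If $r\ge2$ then $s_1=m$, and therefore $2^{(r-2)/2}m\le\bar n$. A Refill adds at most $\lceil\log(\bar n/m)\rceil$ sets. ∎

Let $g_j$ be the number of distinct names having a live record in $S_1\cup\dots\cup S_{j-1}$. The structure does not know this number. With $s_0=0$, define
$$\phi_j=\max\big\{0,\;s_j-4\max(s_{j-1},g_j)\big\},\qquad\Phi=\sum_j\phi_j.$$

A set needs no potential of its own if its predecessor is large, or if many genuine items precede it. The first condition is the one that Consolidate can test. The second takes over when the predecessor is cleaned and split. As a result, a discarded record affects only the next set, and only a true removal affects them all.

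Define the *volume* of the phase to be the sum, over the cleanings in its Refills, of the size of the set before cleaning.

**Lemma 8.** *The volume and $mJ$ are both $O(N_0+u+Ld+mR)$.*

*Proof.* Initially $\Phi=N_0$. We go through the possible changes.

*Flush.* A new record raises one $\phi_j$ by at most 1, and raises no other. A removal lowers each $g_j$ by at most 1, so it raises $\Phi$ by at most $4L$.

*Cleaning $S_1$ from size $x$ to size $x'$.* No $g_j$ changes, and $g_2=x'$. So $\max(s_1,g_2)$ falls from $x$ to $x'$, and $\Phi$ rises by at most $4(x-x')$.

*A join during Refill.* Here $g_2=s_1<m$. The joined set has potential $s_1+s_2\le\phi_1+\phi_2+4m$. The following set gets a larger predecessor, which cannot raise its potential. So $\Phi$ rises by at most $4m$.

*Splitting a clean set of size $x'$.* Its potential was $x'$. The first piece has potential at most $m$. Each later piece is no larger than the number of records before it. Those records are live and have distinct names, so the piece has potential 0. For the set after the pieces, the inner maximum is $x'$ both before and after. So $\Phi$ falls by at least $x'-m$.

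*A join during Consolidate.* The joined set has potential 0, and the following set gets a larger predecessor. So $\Phi$ does not rise.

Let $Z$ be the total size of the sets split in the $R$ Refills, counting a set with at most $m$ records as split into one piece. At most $N_0+u$ records are ever discarded. Since $\Phi\ge0$,
$$Z\le5(N_0+u)+4Ld+4mJ+mR.$$
A split of $x'>m$ records adds $\lceil\log(x'/m)\rceil\le x'/(8m)+4$ sets, and every join removes one. Hence $mJ\le Z/8+4mR$. Substituting shows that $Z$ and $mJ$ obey the stated bound.

The volume is at most $(N_0+u)+Z+mJ$. This counts the discarded records, the survivors that are then split, and the survivors that are then joined. ∎

### 5.4 Analysis

Sorting a set from scratch at every cleaning would cost an extra factor of $\log_{M/B}\frac NB$ per removal. A second potential shows that merging its runs avoids this. Let $f=\Theta(M/B)$ be the number of runs that can be merged in one pass. A record in a run of length $\lambda$ has weight $\log_f(\bar n/\max(\lambda,B))$. Let $\Psi$ be the total weight.

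**Lemma 9.** *Merging $t$ runs with $x$ records in total takes $O(1+t+(x+\Delta)/B)$ I/Os, where $\Delta$ is the resulting decrease in $\Psi$.*

*Proof.* First concatenate and sort the runs shorter than $B$. If $x<B$, this is all that is needed. Otherwise, each of their records loses weight $\log_f(x/B)$, which pays for the sorting.

Place each run of length $\lambda\ge B$ in *tier* $\lfloor\log_f(\lambda/B)\rfloor$, and the one possibly shorter run in tier 0. Process the tiers in increasing order. In tier $i$, all runs but at most one have length at least $Bf^i$. Merge them in groups of $f$, putting the exception in the last group, and place the results in tier $i+1$. All results but the last have length at least $Bf^{i+1}$, so the invariant is maintained. After tier $\lfloor\log_f(x/B)\rfloor$, only one run remains.

A tier holding $y$ records costs $O(1+y/B)$ I/Os. A record that began in a run of length $\lambda$ visits at most $2+\log_f(x/\max(\lambda,B))$ tiers, which is 2 plus the weight that it loses. ∎

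**Lemma 10.** *Maintaining and consulting the ledger takes $O((Ld+mJ+mR)/B)$ I/Os in the phase.*

*Proof.* Each entry takes part in $O(L)$ merges of full lists. The short list is rewritten once per round.

Suppose that a cleaning needs the last $\rho$ removals, and that the oldest list it reads has length $m2^i$. If $i\ge1$, some newer list has length $m2^{i-1}$ and lies entirely within those removals, so $m2^i\le2\rho$. The lists read therefore have total length $O(\rho+m)$. Their lengths grow geometrically, so merging them from newest to oldest costs $O((\rho+m)/B)$.

To bound the sum of the values $\rho$, consider the total, over all sets, of the number of removals since the set's stamp. A removal raises this total by at most $L$. Joins and splits do not raise it, and a cleaning lowers it by $\rho$. So the values $\rho$ sum to at most $Ld$. There are $J+R$ cleanings. ∎

*Proof of Theorem 6.* A record starts with weight at most $\log_f(\bar n/B)$. Shrinking a run from $x$ to $x'$ records raises $\Psi$ by at most $x'\log_f(x/x')=O(x)$. A split raises $\Psi$ by $O(x')$, because the piece sizes are geometric apart from the last. The total decrease in $\Psi$ is therefore at most $(N_0+u)\log_f(\bar n/B)$ plus a constant times the volume.

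Each round creates $O(L)$ runs, and spends $O(L+m/B)$ I/Os on loading $S_1$, distributing its records and passing over the directory. By Lemmas 8–10, the phase costs
$$O\Big(RL+\frac{N_0+u+mR}B\log_{M/B}\frac NB+\frac{Ld}B\Big)$$
I/Os, including the sorting at its end.

Since $m/B=\Omega(\log\frac MB)$, we have $L/m=O(\frac1B\log_{M/B}\frac NB)$, so the second term absorbs the first. Also, $mR\le m+u+d$. The quantity $N_0+m$ is at most a constant times the length of the previous phase, which pays for it. The first phase starts empty and needs no initial I/O.

Thus every operation costs $O(\frac1B\log_{M/B}\frac NB)$, and a removal costs a further $O(L/B)$. Both terms are $O(\frac1B\log\frac NM)$.

For the space bound, write the runs of each Flush back to back, each with a constant-size header, and free them at the end of the phase. Free all other runs when they are merged. Apart from $O(R)$ exceptions, these other runs have at least $m\ge B$ records each. The total is $O(\bar n/B)$ blocks. ∎

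## 6 Shortest paths

### 6.1 Statement of result

We assume that each adjacency list is stored contiguously and can be located in $O(1)$ I/Os. We also assume that numbers can be added, compared, and rounded to a power of two or to a multiple of one.

**Theorem 11.** *Single-source shortest paths in a connected undirected graph with positive edge weights can be computed deterministically in $O(V+\mathrm{sort}(E)+\frac VB\log\frac VM)$ I/Os. For $B\ge\log V$, this is $O(V+\mathrm{sort}(E))$.*

A fast Update is not enough by itself. Dijkstra's algorithm must avoid reinserting settled vertices, and it cannot afford an I/O per edge to recognize them. Kumar and Schwabe use a second queue to schedule a Delete for every edge, but Delete is our expensive operation.

We instead delay each Update until a time that both endpoints of the edge can predict, and cancel it then if necessary. Grouping edges by powers of two is also used in [MZ06].

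### 6.2 Implementation

Let $\mathcal Q$ be a ledger heap of vertices, initially holding the source with key 0. Let $\mathcal P$ be an ordinary external priority queue, on which $n$ insertions and extractions cost $O(\mathrm{sort}(n))$ I/Os [Arg03, FJKT99]. It holds *notices* and *requests*. These are ordered by a *due time*, then by edge, with notices before requests. For an edge $e$ of weight $\omega(e)$, let $\Delta(e)$ be the power of two with $\Delta(e)\le\omega(e)<2\Delta(e)$.

Repeat the following until both queues are empty. The minimum of an empty queue is $\infty$.

- If the smallest key in $\mathcal Q$ is less than the smallest due time in $\mathcal P$, extract that vertex $v$ and *settle* it, with $\mathrm{dist}(v)$ equal to its key. For each edge $e=vz$, let $\tau$ be the least multiple of $\Delta(e)$ greater than $\mathrm{dist}(v)$. Insert a request for $z$ along $e$, with value $\mathrm{dist}(v)+\omega(e)$, due at $\tau$. Also insert three notices from $v$ on $e$, due at $\tau$, $\tau+\Delta(e)$ and $\tau+2\Delta(e)$.
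- Otherwise, extract from $\mathcal P$. If the result is a request for $z$, perform Update on $z$ with its value, unless a notice from $z$ with the same edge and due time has just been extracted.

### 6.3 Analysis

The value of a request is at least its due time. Hence vertices are settled in nondecreasing order of key.

**Lemma 12.** *A request is cancelled if and only if its target is settled.*

*Proof.* We argue by induction over the execution, so we may assume that all distances assigned so far are correct. A notice comes only from a settled vertex, which gives one direction.

When the first element due at $\tau$ leaves $\mathcal P$, all keys in $\mathcal Q$ and all pending values are at least $\tau$. So no vertex is settled until every element due at $\tau$ has left, and no such element is inserted afterwards.

Now consider a request from $v$ for a settled vertex $z$, along $e$ and due at $\tau$. We have $\mathrm{dist}(z)<\tau$. Indeed, either the request was already in $\mathcal P$ when $z$ was settled, or $v$ was settled later and $\mathrm{dist}(z)\le\mathrm{dist}(v)<\tau$. Because the edge is undirected,
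$$\mathrm{dist}(z)\ge\mathrm{dist}(v)-\omega(e)>\tau-3\Delta(e).$$
So $\tau$ is one of the first three multiples of $\Delta(e)$ greater than $\mathrm{dist}(z)$. A notice from $z$ on $e$ is therefore due at $\tau$, and it is extracted before the request, in the same group of at most four elements. ∎

*Proof of Theorem 11.* By Lemma 12, no vertex is settled twice. When a vertex is extracted with key $\kappa$, every edge from a settled vertex to an unsettled one has either produced its Update, or has a pending request of value greater than $\kappa$. This is therefore a valid step of Dijkstra's algorithm, and $\kappa$ is the correct distance.

Reading the adjacency lists takes $O(V+E/B)$ I/Os. There are $O(E)$ operations on $\mathcal P$. There are $O(E)$ Updates and $V$ extractions on $\mathcal Q$. Theorem 6 gives the stated bound. ∎

## 7 Comments

In internal memory, [Iac13] attributes a fast Decrease-Key to cheap distribution among $O(\log n)$ buckets. The same ability suffices in external memory, even though items cannot be reached by pointers. What remains expensive is making sure that a removed item does not reappear. Section 4 shows that this must be paid for again at every scale, and Section 5 shows that the removals alone can pay for it.

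Several questions are left open.

- Our removals cost a $\log\log N$ factor more than Theorem 2 requires. We do not know whether the hashing of [JL19] can be combined with Update at the sorting bound, or whether the extra factor is necessary for comparison-based structures.
- Theorem 2 concerns structures that never err. We have not treated structures that are allowed a small probability of error.
- The ledger heap is amortized, and it needs to know $M$ and $B$. A cache-oblivious version would be of interest.
- Lemma 12 relies on the graph being undirected. In directed graphs, recognizing settled vertices remains the obstacle to a bound of $O(V+\mathrm{sort}(E))$.
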